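# Flipping contractions of smooth fivefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:X\to Z$ be a small contraction of a smooth fivefold such that $-K_X$ is $f$-ample. We classify the germs of $X$ along the fibers of $f$, with no assumption on the exceptional locus or on $|-K_X|$. There are five types, each given by explicit equations. In one of them the exceptional locus is connected and reducible.

## 1. Introduction

We work over $\mathbb C$. By a *flipping contraction* we mean a projective birational morphism $f:X\to Z$ of normal quasi-projective varieties such that $-K_X$ is $f$-ample and the exceptional locus $E$ has codimension at least two. The relative Picard number is arbitrary.

Threefold flipping contractions start from singular varieties. Those with irreducible fiber were classified in [Mo], [KM1], and the study of threefold extremal germs continues in [MP]. Smooth varieties first admit flipping contractions in dimension four. There Kawamata [Ka1] proved that $E$ is a disjoint union of planes with normal bundle $\mathcal O(-1)^{\oplus2}$; see also [AW2]. In dimension five, Occhetta [Oc] described the contractions whose fibers are smooth and whose anticanonical bundle is relatively spanned. Here we treat all smooth fivefolds.

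For integers $a_i\le0$, let $W(1^{n+1},a_1,\dots,a_r)$ be the germ of the total space of $\bigoplus\mathcal O_{\mathbb P^n}(a_i)$ along its zero section. It has homogeneous coordinates of the indicated weights.

**1.1. Theorem.** *Let $f:X\to Z$ be a flipping contraction of a smooth fivefold and let $F=f^{-1}(o)_{\rm red}$ be a non-trivial fiber. Then the analytic germ $(X,F)$ is one of the following, and each type occurs.*

**(1.1.1)** *$X=W(1^3,0,-1,-1)$, $F=\mathbb P^2$, and $E=\mathbb P^2\times(\text{disc})$.*

**(1.1.2)** *$X=W(1^4,-1,-1)$ and $E=F=\mathbb P^3$.*

**(1.1.3)** *$X=W(1^4,-1,-2)$ and $E=F=\mathbb P^3$.*

**(1.1.4)** *$X\subset W(1^5,-1,-1)$ is a smooth hypersurface*
$$q(x_0,\dots,x_4)+y_1c_1+y_2c_2=0,$$
*where $q$ is a quadratic form of rank at least $3$ and $c_1,c_2$ have weight $3$. Here $E=F$ is the quadric $q=0$.*

**(1.1.5)** *$X\subset W(1^5,0,0,-1,-1)$ is given, in coordinates $x_{11},x_{12},x_{21},x_{22},w,z_1,z_2,u_1,u_2$, by the five Pfaffian equations*
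$$\begin{aligned}x_{11}x_{22}-x_{12}x_{21}&=z_1\psi,\\ x_{1j}u_2-x_{2j}u_1&=z_1z_j\qquad(j=1,2),\\ x_{i2}z_1-x_{i1}z_2&=\psi u_i\qquad(i=1,2),\end{aligned}$$
*where $\psi$ has weight $2$ and contains the monomial $w^2$. Here $F$ is a quadric of rank $4$, and $E=F\cup(\mathbb P^2\times\text{disc})$. The two components meet along a plane.*

The first four types are familiar toric and hypersurface flips. We have not found (1.1.5) in the literature. In every case the flip is the opposite $\mathbb C^*$-quotient, which gives the following.

**1.2. Corollary.** *The divisor $-K_X$ is $f$-very ample, and every reduced fiber of $f$ is irreducible and normal. The flip $X^+$ is smooth in cases (1.1.1) and (1.1.2). It has a single point $\frac12(1,1,1,1,1)$ in case (1.1.3), and a curve of hypersurface double points in cases (1.1.4) and (1.1.5).*

Theorem 1.1 is deduced from the technical Theorem 2.4. The normalizations of the components of $E$ are easily listed, and the main work is to determine how they map to $X$. The proof is divided as follows.

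| Case | Section |
|---|---|
| some component normalizes to a compact smooth scroll (impossible) | §4 |
| $\dim F=2$ | §5 |
| $\dim F=3$, $E$ irreducible | §6 |
| $\dim F=3$, $E$ reducible | §7 |

## 2. Notation and the technical theorem

**2.1. Set-up.** Let $f$ and $F$ be as in 1.1. Put $K=K_X$ and $L=-K$. We freely shrink $Z$ to a Stein neighborhood of $o$; algebraic results are applied on a suitable étale neighborhood. A component $E_i$ of $E$ is *compact* if it lies in $F$.

Let $\nu:E'=\bigsqcup E_i'\to E$ be the normalization. Let $\Sigma\subset E$ be the closure of the set of points with more than one preimage, and put $\Sigma'=\nu^{-1}(\Sigma)$. Surfaces in $\Sigma$ or $\Sigma'$ are called *double*.

The relative Kawamata–Viehweg and Akizuki–Nakano theorems give
$$H^i(X,jL)=0\quad(i>0,\ j\ge-1),\qquad H^2(X,T_X)=H^2(X,\Omega^4_X\otimes L)=0.\tag{2.1.1}$$

**2.2. Rational curves.** Degrees are taken with respect to $L$. *Lines* and *conics* are rational curves of degree $1$ and $2$. Let $M_d$ be the space of genus zero stable maps of degree $d$ to fibers of $f$, and let $U_d\to X$ be the space of such maps with one marked point. A stable map is *smoothable* if it is a limit of maps with irreducible source.

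Locally $M_d$ is cut out by $r$ equations in a smooth space of dimension $r+d+2$. Hence:

* **(2.2.1)** Each component of $M_d$ has dimension at least $d+2$. Where equality holds, $M_d$ is a local complete intersection (lci).
* **(2.2.2)** No germ of $M_d$ is disconnected by a closed subset of dimension $\le d$ [SGA2, XIII].
* **(2.2.3)** If $M_1$ has dimension $3$ at a point, a punctured neighborhood of that point is simply connected [Ha].

An irreducible curve not contained in $\Sigma$ lifts uniquely to $E'$. Limits of such curves also lift.

**2.3. Scrolls.** A *scroll* is a normal threefold $V\not\simeq\mathbb P^3$ with a birational morphism $P=\mathbb P(\mathcal E)\to V$. Here $\mathcal E$ is a rank three bundle on a smooth curve $B$, and $L$ pulls back to $\mathcal O(1)$. The images of the fibers of $P\to B$ are *planes*. We use the same word for linear planes of $(\mathbb P^3,\mathcal O(1))$. Subvarieties of a scroll that lie in no plane are *horizontal*.

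If $B$ is compact, then $\mathcal E$ is nef and $P\to V$ contracts exactly $\mathbb P(\mathcal Q)$, where $\mathcal Q$ is the maximal quotient of degree zero. According as $\mathcal Q$ has rank $0$, $1$ or $2$, we call $V$ a *smooth scroll*, a *point cone* or a *line cone*.

For $\mathcal E=\mathcal O(a)\oplus\mathcal O(b)\oplus\mathcal O(c)$ on $\mathbb P^1$ with $a\le b\le c$, we write $V=S(a,b,c)$. A horizontal curve not contained in the subscroll $S(a,b)$ has degree at least $c$. A scroll has at most one horizontal line unless it is $S(0,1,c)$ or $S(1,1,c)$.

Put $Y_b=S(0,b,b)$. This is the cone over $(\mathbb P^1\times\mathbb P^1,\mathcal O(1,b))$. We denote its divisorial sheaves by $\mathcal O(i,j)$, so that planes have class $(0,1)$. The cone $Y_1$ is the quadric of rank $4$, and it has a second family of planes.

**2.4. Theorem.** *The fiber $F$ is lci, and its conormal bundle $N^*$ is one of the following.*

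| Case | $F$ | $L\vert_F$ | $N^*$ |
|---|---|---|---|
| (1.1.1) | $\mathbb P^2$ | $\mathcal O(1)$ | $\mathcal O\oplus\mathcal O(1)^2$ |
| (1.1.2) | $\mathbb P^3$ | $\mathcal O(2)$ | $\mathcal O(1)^2$ |
| (1.1.3) | $\mathbb P^3$ | $\mathcal O(1)$ | $\mathcal O(1)\oplus\mathcal O(2)$ |
| (1.1.4) | normal quadric | $\mathcal O(1)$ | $\mathcal O(1)^2$ |
| (1.1.5) | $Y_1$ | $\mathcal O(1)$ | $0\to\mathcal O(2,1)\to N^*\to\mathcal O(0,1)\to0$ |

**2.5.** In the first four cases this implies Theorem 1.1, as follows. Write $N^*=\bigoplus\mathcal O(a_i)$. The sheaf $\mathcal O(1)$ extends to $X$, because $\operatorname{Pic}X=H^2(F,\mathbb Z)$. We have $H^1(F,S^kN^*(j))=0$ for all $k$ and $j$. By the theorem on formal functions, the coordinates on $F$ lift to sections of $\mathcal O_X(1)$, and the summands of $N^*$ lift to sections of $I_F(-a_i)$. These sections embed the germ $X$ in the stated space $W$, with codimension $0$ or $1$. The last case is treated in 7.7.

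## 3. Preliminary results

**3.1. Lemma.** *Each $E_i$ has dimension $3$.*

(i) *If $E_i$ is not compact, then $E_i'=\mathbb P^2\times(\text{disc})$. Its general plane is a whole fiber of $f$ and has normal bundle $\mathcal O\oplus\mathcal O(-1)^2$.*

(ii) *If $E_i$ is compact, then $(E'_i,L)$ is $(\mathbb P^3,\mathcal O(2))$, $(\mathbb P^3,\mathcal O(1))$, a smooth quadric, or a scroll other than $S(1,1,1)$.*

*Proof.* By [Ka2], $E_i$ is covered by rational curves. Take one of minimal degree $d$ through a very general point, and let $s$ be the dimension of a general fiber of $f|_{E_i}$. Bend-and-break and (2.2.1) give $d+2\le\dim E_i+s-2$. Hence $\dim E_i=3$, $s\ge2$ and $d\le2$.

If $s=2$, apply Kawamata's theorem ([Ka1], [AW2]) over a general hyperplane section of $Z$. Then $E_i'$ is a $\mathbb P^2$-bundle by [AD, Prop. 4.10].

Let $s=3$. If $d=2$, the curves through a general point form a proper two-dimensional family, so $E_i'\simeq\mathbb P^3$ by [CMS, Th. 0.2]. If $d=1$, the curve has anticanonical degree at least $3$ on a resolution $\tilde E_i$. Thus $K_{\tilde E_i}+2L$ is not pseudo-effective. By [An, Th. 5.1], $E_i'$ is $\mathbb P^3$, a quadric, a scroll, or the cone over the Veronese surface. This cone and $S(1,1,1)$ are covered by lines having only two-dimensional deformations, contrary to (2.2.1). ∎

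**3.2. Lemma.**

(i) *The form $L\cdot\alpha\cdot\beta$ on the span of the compact components is positive definite, and $L\cdot E_i^2$ is even for compact $E_i$.*

(ii) *Let $\mathcal Z$ be the space of two-dimensional $\mathbb Q$-cycles on $\nu^{-1}(F)$ whose direct image is the zero cycle. Let $h_i$ be $L\cap E_i'$ if $E_i$ is compact, and the plane over $o$ otherwise. Then the map*
$$\mathcal Z\oplus\bigoplus\mathbb Qh_i\longrightarrow H_4(\nu^{-1}(F),\mathbb Q)$$
*is injective.*

*Proof.* (i) The restriction of $f$ to a general member of $|mL|$, $m\gg0$, is semismall. So definiteness follows from the Signature Theorem of [dCM, §2.1]. Riemann–Roch gives $\sum(-1)^k\dim\operatorname{Ext}^k_X(\mathcal O_{E_i},\mathcal O_{E_i})=\frac12L\cdot E_i^2$.

(ii) Since $f$ is semismall outside $o$, the group $H_5(F)$ is pure of weight $-5$ [dCM, §2.1, Contractibility Criterion]. By the Mayer–Vietoris sequence of $\nu$, the kernel of $\mathcal Z\to H_4(\nu^{-1}(F))$ comes from $H_5(F)$. It has weight $-4$, so it is zero.

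It remains to see that the classes $\nu_*h_i$ are independent. For non-compact $E_j$ we have $E_k\cdot h_j=\delta_{jk}$ by 3.1. Now apply (i). ∎

**3.3. Lemma.** *Let $V=E_i'$ be compact, and suppose that every non-zero effective Weil divisor on $V$ moves. Then $V\to X$ is unramified in codimension one. Its reflexive normal sheaf $N$ satisfies $\det N=K_V+L$ and $H^0(N)=0$.*

*Proof.* The only perverse cohomology of $Rf_*\mathbb Q[5]$ in positive degree is the skyscraper $H^6(F)$, in degree one. The graded de Rham complex of a Hodge module lives in degrees $\le0$. So Saito's direct image theorem [Sa] gives
$$R^3f_*\Omega^3_X=H^6(F,\mathbb C),\qquad R^3f_*\Omega_X^4=0.$$

For compact $E_k$, let $R_k\subset E'_k$ be the ramification divisor. The map $\Omega^3_X\to\bigoplus\nu_*\omega_{E_k'}(-R_k)$ is generically surjective, hence surjective on $H^3$. By duality, $\sum h^0(\mathcal O(R_k))\le\dim H^6(F)$. The right side is the number of compact components. Hence no $R_k$ moves, and $R_i=0$.

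In the same way, the map $\Omega_X^4\to\nu_*(\omega_V\otimes N^*)^{**}$ gives $H^0(N)=0$. ∎

**3.4.** The flip $f^+:X^+\to Z$ exists by [BCHM]. Fix a sufficiently divisible $m$. Let $\mathfrak a$ be the base ideal of $|mK|$; its zero set is $E$. Take two general members $G_1,G_2\in|mK|$ and write
$$L^2\equiv\frac1{m^2}\,G_1\cdot G_2=\sum e_iE_i+T.\tag{3.4.1}$$
Here $e_i>0$, and $T$ is an effective $\mathbb Q$-cycle with no component in $E$.

**3.5. Lemma.** *If $\dim(f^+)^{-1}(o)\le1$, then $T=0$. Otherwise $T\cap E$ is a non-empty finite union of general planes of compact smooth scrolls. Each of these scrolls is immersed along its general plane, with normal bundle $\mathcal O(-1)^2$ there.*

*Proof.* The first assertion is clear. Discrepancies increase under flips, so every divisor centered in the flipped locus has discrepancy greater than $1$ over $X^+$. In particular the flipped locus has dimension at most $2$.

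Let $A$ be a surface in $(f^+)^{-1}(o)$. By [Ka3] and [Ma], $X^+$ is smooth at a general point of $A$. Blow up $A$ there, and let $S\subset\tilde X$ be the exceptional divisor. It has discrepancy $2$ over $X^+$, hence discrepancy $1$ over $X$. So it is the divisor obtained by blowing up a compact component $E_i$.

Let $\tilde\Pi\simeq\mathbb P^2$ be a general fiber of $S\to A$. The map $p:\tilde X\dashrightarrow X$ is given by a subsystem of $|-mK_{X^+}-mS|$, which has degree $m$ on $\tilde\Pi$. A general line $l\subset\tilde\Pi$ is not contracted, since $S$ dominates $E_i$. As $mL\cdot p(l)\ge m$, there are no base points on $l$.

Wherever $p$ is defined near $\tilde\Pi$, its Jacobian vanishes to order one along $S$. So $dp$ has rank $4$ on $S$, and $dp|_{T_S}$ has constant rank $3$. Thus $S$ maps submersively to the smooth immersed locus of $E_i'$. The relative tangent bundle has degree $3-\deg T_{E_i'}|_l\le0$ on $l$, by (2.2.1). If $p(\tilde\Pi)$ were a curve, this bundle would be $N_{l/\tilde\Pi}=\mathcal O(1)$.

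Hence $p(\tilde\Pi)$ is a surface. Since $L^2\cdot p(\tilde\Pi)\ge1$, the map $p$ is defined along $\tilde\Pi$, and the image is a plane $\Pi$. The line bundle $N_{\Pi/E_i'}$ is a quotient of $N_{\tilde\Pi/S}=\mathcal O^2$, so it is trivial. Therefore $E_i'$ is a smooth scroll. On $\Pi$ its normal bundle has degree $-2$ and contains $N_S=\mathcal O(-1)$ as a subbundle.

Finally, the transform of $T$ meets the flipped locus only at finitely many general points of such surfaces $A$. ∎

**3.6. Adjunction.** Let $E_i$ be compact and put $V=E_i'$. Let $\tau_i/m$ be the log canonical threshold of $\mathfrak a$ at the generic point of $E_i$. By [dFEM],
$$e_i\tau_i^2\ge4.\tag{3.6.1}$$
If equality holds, the integral closure of $\mathfrak a$ at that point is a power of the maximal ideal.

Let $\Delta_i\equiv\tau_iK$ be a combination, with small coefficients, of many general members of $|mK|$. Then $E_i$ is an lc center of $(X,\Delta_i)$. By [FH, Th. 1.2] there is a generalized pair $(V,B_V+M_V)$ with $B_V\ge0$ and
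$$K_V+B_V+M_V\equiv-(1+\tau_i)L.\tag{3.6.2}$$
Its non-klt locus maps onto the set of points of $E_i$ that lie in the non-lc locus or in another lc center of $(X,\Delta_i)$. Minimal lc centers are normal, so this set contains the non-normal locus of $E_i$.

**3.7. Lemma.**

(i) *If $V$ is a scroll, then $\tau_i\le2$ and $e_i\ge1$.*

(ii) *Suppose that $e_i\le4$ if $(V,L)=(\mathbb P^3,\mathcal O(2))$, that $e_i\le\frac12$ if $(V,L)=(\mathbb P^3,\mathcal O(1))$, and that $e_i\le1$ otherwise. Then $E_i$ is $\mathbb P^3$ or a normal quadric. Near $E_i$ the pair $(X,\Delta_i)$ is lc, with non-klt locus $E_i$. Equality holds in (3.6.1), except possibly for $(\mathbb P^3,\mathcal O(1))$.*

*Proof.* For a scroll of degree $d$ over a curve of genus $g$, intersecting (3.6.2) with $L^2$ gives $(\tau_i-1)d\le2-2g$. So $\tau_i\le2$, with equality only for quadrics. This proves (i).

In (ii), it follows that $V$ is $\mathbb P^3$ or a quadric. For $(\mathbb P^3,\mathcal O(1))$, the divisor $B_V+M_V$ has degree at most $3-2\sqrt2<1$. In the other cases $B_V+M_V\equiv0$, and (3.6.1) is an equality. So the generalized pair is klt in every case, and 3.6 applies. ∎

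**3.8.** Let $C'\subset E'$ be a line or a conic, of degree $d$, and let $C$ be the induced stable map to $X$. Call $C'$ *movable* if it has deformations in $E'$ that are not contained in $\Sigma'$. Let $\mathcal A$ be the union of those components of the germ $(M_d,C)$ whose general members are not contained in $\Sigma$ and lift to deformations of $C'$.

**Lemma.** *Suppose that $C'$ is movable and that the members of $\mathcal A$ contained in $\Sigma$ form a family of dimension at most $d$. Then $\mathcal A$ is the whole germ. In particular, every small deformation of $C$ comes from one of $C'$, and $C$ has no other movable lift.*

*Proof.* A curve lying both in $\mathcal A$ and in another component is contained in $\Sigma$. Apply (2.2.2). ∎

**3.8.1.** Let $V$ be a scroll other than $Y_1$. The lemma applies to every line in a non-double plane of $V$, except the vertex of a line cone. Near such a line, $M_1$ is therefore homeomorphic to the variety of lines in planes of $V$.

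In particular, $S(0,1,c)$ with $c\ge2$ does not occur. Indeed, the lines in which its planes meet $S(0,1)\simeq\mathbb P^2$ deform to horizontal lines.

**3.9.** Let $\mathcal U\subset U_1\times_XU_{d-1}$ be an open set of non-smoothable curves with two components. Let $T_1$ and $T_2$ be the tangent lines to the two branches at the node. The splitting axiom for virtual classes [Be] gives, in the Chow group of $\mathcal U$,
$$c_1(T_1\otimes T_2)\cap[M_d]^{\rm vir}=\delta^!\big([U_1]^{\rm vir}\times[U_{d-1}]^{\rm vir}\big),\tag{3.9.1}$$
where $\delta$ is the diagonal of $X$.

**Lemma.** *Let $P\to V$ be a compact smooth scroll or a point cone other than $Y_1$. Let $(y,C)\in P\times_XU_{d-1}$, where $C$ is irreducible and $y$ lies in a non-double plane $\Pi$. Suppose that $P\times_XU_{d-1}$ has dimension at most $d+1$ at $(y,C)$. Then $l\cup C$ is smoothable for some line $l$ with $y\in l\subset\Pi$.*

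*Proof.* Suppose not. Let $\mathcal B$ be a small Zariski neighborhood of $(y,C)$. By 3.8.1, the curves $l\cup C$ over $\mathcal B$ form an open set $\mathcal U$ as above. Up to homeomorphism it is a $\mathbb P^1$-bundle over $\mathcal B$. It has the expected dimension $d+2$, so $[M_d]^{\rm vir}$ is a positive combination of its components.

Push (3.9.1) forward to $\mathcal B$. The right side is pulled back from $\mathcal B$, so it gives zero. The bundle $T_1\otimes T_2$ has degree $-1$ on the fibers, so the left side gives a negative combination of the components of $\mathcal B$. This is a contradiction. ∎

**3.10. Corollary.** *The only possible point cones are $Y_1$ and $Y_2$.*

*Proof.* Let $V\ne Y_1$ be a point cone. Take $y$ over the vertex in a general plane, and let $C$ be a general line through the vertex in another general plane. Off the diagonal, $P\times_XP$ has dimension at most $2$. So 3.9 applies with $d=2$, and some $l\cup C$ is smoothable.

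The smoothing lifts to $V$. By 3.8, its limit there is $l\cup C$, which lies in no plane. Hence $V$ contains horizontal conics through general points. Thus $V=S(0,b,c)$ with $c\le2$, and 3.8.1 excludes $S(0,1,2)$. ∎

**3.11. Proposition.** *Let $D\subset E$ be a double surface. Then one of the following holds.*

(i) *All surfaces over $D$ are planes, and they map birationally onto $D$.*

(ii) *There are exactly two surfaces over $D$. They are the quadrics $S(1,1)$ in two different scrolls $S(1,1,k_1)$ and $S(1,1,k_2)$, and they map birationally onto $D$. The horizontal ruling of each corresponds to the non-horizontal ruling of the other.*

*Proof.* Call a surface *small* if $h^0(K_{\tilde S}+L)=0$ on a resolution $\tilde S$. After the $L$-trivial $(-1)$-curves are contracted, $K_{\tilde S}+L$ is not nef, by [Ka4, Th. 3.1]. So a surface is small exactly when it is covered by lines or its normalization is the Veronese surface.

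*Step 1. Every surface $D'$ over $D$ is small.* This is clear on non-compact components.

Suppose that there are two such surfaces $D'$, $D''$ on compact components, and that $s$ is a non-zero $L$-valued two-form on a resolution of $D'$. Choose a form $s''$ on a resolution of $D''$ such that the traces of $s$ and $s''$ to $D$ cancel. By Kawamata–Viehweg vanishing on a resolution of the compact components, $s$ and $s''$ are the residues of an $L$-valued three-form with no other poles. Since the traces cancel, this form is a section of $\omega\otimes L$ on the union of the compact components. But $H^3(K)=0$ on that union by (2.1.1), contradicting duality.

Suppose next that $D'$ is the only such surface on compact components. If $D'\to D$ is birational, then $D$ is also the image of a plane of a non-compact component, and we are done. Otherwise $D'$ has coefficient at least $1$ in $B_V$, by 3.6. We now use (3.6.2) and $\tau_i>0$.

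* On $(\mathbb P^3,\mathcal O(1))$, the surface $D'$ has degree at most $2$.
* On $(\mathbb P^3,\mathcal O(2))$ and on the smooth quadric, it is a member of $|\mathcal O(1)|$.
* On a scroll, it has degree $k\le1$ on planes. For smooth scrolls and point cones, intersect (3.6.2) with a general line. For line cones, intersect with $L^2$ to get $kd\le D'\cdot L^2<2-2g+d$.

In each case $D'$ is small.

*Step 2. If $D'$ is not a plane, then $D'\to D$ is birational.* First we find a covering family of movable curves on $D'$ to which 3.8 applies.

If $D'$ is covered by lines, take a one-dimensional family of them. If $D'=S(1,1)\subset S(1,1,k)$, choose the non-horizontal ruling. If $D'$ normalizes to the Veronese surface, take its two-dimensional family of conics. In that case the component is $\mathbb P^3$, a quadric or a rational cone. Its smooth locus is homogeneous, so the conics are movable.

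By 3.8, a general curve of the family has only one movable lift, and it has no more deformations in $D$ than in $D'$.

In the case of lines, it follows that $D$ does not normalize to a plane. So exactly one line of the family passes through a general point of $D$, and uniqueness of the lift gives birationality. In the Veronese case, a map of degree greater than one would make the normalization of $D$ a plane or a quadric. There the conics would have at least three-dimensional deformations.

*Step 3.* If one surface over $D$ is a plane, then $L^2\cdot D=1$, and Step 2 gives (i).

Otherwise there are at least two surfaces over $D$, each birational to $D$. The movable curves on one of them correspond to non-movable curves on every other. Such curves can only be the horizontal lines of $S(1,1)\subset S(1,1,k)$. A quadric has only two rulings, so we get (ii). ∎

## 4. Case of a compact smooth scroll

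**4.1.** In this section we assume that $P_1=E_1'$ is a compact smooth scroll, and derive a contradiction. Let $\Pi_1$ be a general plane of $P_1$. We write $\Pi_k$ similarly for a general plane of a smooth scroll $E_k'$.

If $P_1$ occurs in 3.11(ii), we call the other scroll $P_2=E_2'$ its *partner*. We then denote the common quadric by $D$, and the point of $P_2$ corresponding to $y\in D\subset P_1$ by $y_2$. By 3.11, the only possible curve in $\Pi_1\cap\Sigma'$ is the line $c=\Pi_1\cap D$.

**4.2. Lemma.** *Let $y\in\Pi_1$ and $y'\in E'_j$ be distinct points with the same image. Then $P_1$ has a partner $P_2\simeq S(1,1,2)$, and $y\in c$. If $y'\ne y_2$, then $y'$ lies on a plane with the same image as the plane of $P_2$ through $y_2$. Moreover, either $E_j'$ is a smooth scroll, or $L\cap E_j$ is numerically proportional to $\Pi_2$.*

*Proof.* By a *test curve* we mean one of the following:

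* a line through $y'$;
* a conic through $y'$ not contained in $\Sigma'$, if $E_j'=(\mathbb P^3,\mathcal O(2))$;
* a horizontal conic through $y'$ that misses the vertex and is not contained in $\Sigma'$, if $E_j'=Y_2$.

Since $\Pi_1$ is general, $y'$ is not the vertex of a point cone.

For every test curve $C$, some $l\cup C$ with $y\in l\subset\Pi_1$ is smoothable. This is clear if $C$ lifts to a line through $y$ in $\Pi_1$. Otherwise we apply 3.9. The space $U_1$ is the union of the spaces of pointed lines of the components. These have relative dimension $1$ over the bundles $\mathbb P(\mathcal E)$ and over smooth quadrics, and relative dimension $2$ over $\mathbb P^3$. By 3.11, $P_1$ shares no horizontal surface with a $\mathbb P^3$. So $P_1\times_XU_1$ has dimension at most $3$ at $(y,C)$. For a test conic the corresponding dimension is at most $2+2$.

Suppose that some test curve $C$ is not contained in $\Sigma'$. Then the smoothing lifts, so $l$ lifts through $y'$. Hence $l=c$ and $y'=y_2$. Applied to a general $y\in c$ and to $y'=y_2$, the same argument produces a horizontal conic in $P_2$ not contained in $D$. Thus any partner is $S(1,1,2)$.

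Suppose now that all test curves lie in $\Sigma'$. By 3.11, $E_j'$ is then a smooth scroll, a line cone or $Y_1$, and all planes through $y'$ are double. Let $C$ be a general line through $y'$ in one of them. The smoothing of $l\cup C$ is not contained in $\Sigma$: otherwise $l=c$ and $C\subset D$, whereas only finitely many lines of $D$ pass through a given point. So the smoothing lifts, and $C$ lifts through $y$ or $y_2$.

Being general, this lift of $C$ lies in a plane. That plane is not $\Pi_1$, which is not double. So every plane through $y'$ has the same image as the plane through $y_2$. The last assertion follows. ∎

By symmetry, both scrolls of a pair are $S(1,1,2)$. Therefore
$$L\cap(E_1-E_2)\equiv2(\Pi_1-\Pi_2),\tag{4.2.1}$$
and $\Pi_1\not\equiv\Pi_2$ by 3.2(i).

**4.3. Lemma.** *If $P_1$ has a partner, then no plane of $P_1$ is double.*

*Proof.* By 3.2(ii), two planes of $P_1$ cannot have the same image. Suppose that $E_3\ne E_1$ contains the image of a plane of $P_1$. Then $E_3\ne E_2$, and $E_3$ meets $\Pi_2$. Apply 4.2 to $P_2$.

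If $L\cap E_3$ is proportional to $\Pi_1$, then $E_3\cdot\Pi_1\ne0$ by 3.2(i). So $E_3$ meets $\Pi_1$, and 4.2 gives $\Pi_1\equiv\Pi_2$, which is impossible. Thus $E_3'$ is a smooth scroll, possibly non-compact, with $\Pi_3\equiv\Pi_1$.

Some component of the cycle (3.4.1) has non-zero intersection with this class. By 3.5, some $E_k$ then meets both $\Pi_1$ and $\Pi_3$. We apply 4.2 in each of three cases.

* If $k=3$, then $\Pi_2\equiv\Pi_3\equiv\Pi_1$, which is impossible. So $k\ne3$, and then $E_3'$ is compact and has a partner $E_4'$.
* If $k=1$, then $\Pi_4\equiv\Pi_1\equiv\Pi_3$, which is impossible.
* Otherwise $\Pi_2\equiv\Pi_4$. Then (4.2.1) gives $L\cap(E_1-E_2)\equiv L\cap(E_3-E_4)$, contrary to 3.2(i). ∎

**4.4. Proposition.** *No $E_i'$ is a compact smooth scroll. Hence $\dim(f^+)^{-1}(o)\le1$, $T=0$, and $E=G_1\cap G_2$ as a set.*

*Proof.* By 3.7(ii) it suffices to find a compact smooth scroll with $e_i\le1$.

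If $P_1$ has no partner, then $\Pi_1$ meets neither $T$ nor any other component. So (3.4.1) gives $e_1(E_1\cdot\Pi_1)=1$, and $e_1\le1$.

Suppose that $P_1$ has a partner. We claim that $E_2\cdot\Pi_1=0$. Let $D^\circ\subset D$ be the part lying over a small Zariski open subset of the base of $P_1$. Let $\mathcal U$ consist of the curves $l_1\cup l_2$ with node in $D^\circ$, where $l_i\not\subset D$ is a line in a plane of $P_i$.

By 3.8.1, 4.2 and 4.3, $\mathcal U$ is open in $U_1\times_XU_1$. Its members are not smoothable. Otherwise $l_2$ would lift to a ruling of $D\subset P_1$, and so would have two movable lifts.

The set $\mathcal U$ is an $\mathbb A^2$-bundle over $D^\circ$, of the expected dimension $4$, and $T_i\simeq N_{D/P_i}$ on it. So (3.9.1) is an identity in $\operatorname{Pic}(D^\circ)\otimes\mathbb Q$. Take degrees on $c$. The left side gives a multiple of $1+(-1)=0$. The right side gives a positive multiple of $E_2\cdot\Pi_1$. This proves the claim.

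By symmetry, (3.4.1) now reads
$$e_i(E_i\cdot\Pi_i)+T\cdot\Pi_i=1\qquad(i=1,2),$$
and $T\cdot\Pi_i\ge0$ because the intersection is finite. If $T$ misses $\Pi_1$, then $e_1\le1$. Otherwise $P_2$ is one of the scrolls of 3.5. Then $E_2\cdot\Pi_2=1$, and $e_2\le1$. ∎

## 5. Case $\dim F=2$

**5.1. Lemma.** *$R^2f_*\mathcal O(2K)=0$.*

*Proof.* The sheaf $\mathcal O(-K_{X^+})$ is Cohen–Macaulay [KM2, 5.25]. Hence the Grothendieck dual of $Rf^+_*\mathcal O(-K_{X^+})$ is
$$Rf^+_*\mathcal O(2K_{X^+})[5]=f_*\mathcal O(2K)[5].$$
The dual of $f^+_*\mathcal O(-K_{X^+})=Rf_*L$ is $Rf_*\mathcal O(2K)[5]$.

Put $\mathcal R=R^1f^+_*\mathcal O(-K_{X^+})$. The fibers of $f^+$ have dimension at most one, so $\tau_{\ge1}Rf_*\mathcal O(2K)$ is the dual of $\mathcal R$, shifted by $[-3]$. This complex is supported at $o$ by 3.1(i). Hence $\mathcal R$ has finite length, and the complex lives in degree $3$. ∎

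**5.2.** By [AW1], $L$ is spanned, so three general sections generate it. Their Koszul complex, together with (2.1.1) and 5.1, shows that they generate $\bigoplus_{j\ge0}H^0(jL)$ over $\mathcal O_Z$. So $X\subset\mathbb P^2\times Z$, the scheme fiber is $\mathbb P^2$, and $N^*$ is spanned.

The fiber $F$ is numerically equivalent to a plane as in 3.1(i). Hence $c_1(N^*)=2$ and $c_2(N^*)=1$. The quotient of $N^*$ by a general section is a spanned rank two bundle. A general section of this quotient vanishes at one point, so the quotient is $\mathcal O(1)^2$. Therefore $N^*=\mathcal O\oplus\mathcal O(1)^2$, and we obtain (1.1.1).

## 6. Case $\dim F=3$ and $E$ irreducible

**6.1.** Now $E=F$, and (3.4.1) reads $L^2\equiv eF$. If $F'$ is a scroll, intersecting with a plane gives $e\le1$. In general $e\,(L\cdot F^2)=L^3\cdot F$, and $L\cdot F^2\ge2$ by 3.2(i). So 3.7(ii) applies in all cases, and $F$ is $\mathbb P^3$ or a normal quadric.

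**6.2. Subcase $(\mathbb P^3,\mathcal O(2))$ or a quadric.** Here $\det N^*=\mathcal O(2)$ and (3.6.1) is an equality. Let $n=2m$ in the first case and $n=m$ in the second. The leading term of a general section of $mK$ is a section of $S^n(N^*(-1))$, with distinct roots at the generic point of $F$.

Its discriminant is a non-zero constant, since $\det(N^*(-1))$ is trivial. As $F$ is simply connected, the roots give $n\ge3$ disjoint sections of $\mathbb P(N^*)$. Hence $N^*=\mathcal O(1)^2$, and we obtain (1.1.2) or (1.1.4).

**6.3. Subcase $(\mathbb P^3,\mathcal O(1))$.** Here $2<\tau\le3$ by (3.6.1) and (3.6.2). So the even number $c_2(N^*)=L\cdot F^2=1/e$ is at most $9/4$, and hence equals $2$.

Nadel vanishing for $(X,\Delta)$ gives $H^i(I_F\otimes jL)=0$ for $i>0$ and $j\ge-3$. Thus $L$ is spanned, and $I_F$ is spanned by Castelnuovo–Mumford regularity. A general section of $N^*$ vanishes on a smooth curve of degree $2$ with canonical bundle $\mathcal O(-1)$, that is, on a conic. Hence $N^*=\mathcal O(1)\oplus\mathcal O(2)$, and we obtain (1.1.3).

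**6.4. Example.** The hypersurface (1.1.4) is smooth if $c_1$ and $c_2$ have no common zero on $\operatorname{Sing}F$. General cubics $c_i(x)$ have this property for each of the ranks $3$, $4$ and $5$.

## 7. Case $\dim F=3$ and $E$ reducible

**7.1.** By 3.11 and 4.4, all double surfaces are planes. Since $E=G_1\cap G_2$, the set $E$ is locally connected in codimension one.

Let $\Gamma$ be the bipartite graph whose vertices are the components and the double surfaces of $E$, and whose edges are the double planes of $E'$. It is connected. Let $n$ be the number of point cones and $n'$ the number of other components. Then
$$\dim\mathcal Z=n+n'-1+b_1(\Gamma).$$
The classes of surfaces span a subspace of $H_4(\nu^{-1}(F))$ of dimension $2n+n'$. So 3.2(ii) gives
$$n'+b_1(\Gamma)\le1.\tag{7.1.1}$$

**7.2. Lemma.** *The graph $\Gamma$ is a tree.*

*Proof.* Otherwise every component is $Y_1$ or $Y_2$. Some $Y_1$ has double planes in both families, since otherwise a cycle of $\Gamma$ would give a non-zero element of $\mathcal Z$ homologous to zero. Let $\ell$ be the line in which two such planes meet.

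Transport $\ell$ repeatedly by the isomorphisms between planes with the same image. This gives a finite connected bipartite graph $\mathcal G$. Its vertices of the first kind are the resulting lines in $E'$, and they have valence at most $2$. Its vertices of the second kind are the resulting lines in the normalizations of double surfaces, and they have valence at least $2$.

Apart from $\nu(\ell)$ itself, lines near $\nu(\ell)$ are identified only along double planes. So the fundamental group of a punctured neighborhood of $\nu(\ell)$ in $M_1$ surjects onto $\pi_1(\mathcal G)$. By (2.2.3), $\mathcal G$ is a tree.

Take leaves $\ell_1$, $\ell_2$ of $\mathcal G$ on opposite sides of $\ell$, and general points $y_i\in\ell_i$ with the same image. The branches of $E$ at $y_1$ and $y_2$ share no surface. Only one double plane passes through $y_i$. If $y_i$ lies on $Y_{b_i}$, take a general curve $C_i$ of degree $b_i$ through $y_i$ that is horizontal for the family containing this plane.

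The curves $C_i$ are not contained in $\Sigma'$, so $C_1\cup C_2$ is not smoothable. Its deformations therefore have dimension at most $1+b_1+b_2$, contrary to (2.2.1). ∎

**7.3. Lemma.** *The normalization $E'$ has exactly two components, a cone $Y=Y_b$ and a component $E_0'$, and they are glued along a single plane $D$. Either $E_0$ is non-compact, or $(E_0',L)=(\mathbb P(1,1,d,d),\mathcal O(d))$ with $d\ge1$.*

*Proof.* Suppose that two point cones $E_1$, $E_2$ share a plane $D$. Let $\Pi_1\equiv\Pi_2\equiv D$ be general planes of the corresponding families. Since $\Gamma$ is a tree, each $E_k$ has finite intersection with $\Pi_1$ or with $\Pi_2$. So $E_k\cdot D\ge0$ for all $k$. Moreover, $E_1$ meets $\Pi_2$ in a finite set containing the vertex of $E_2$, and symmetrically. Then (3.4.1) gives $e_1+e_2\le1$, contrary to 3.7(i).

By (7.1.1), $E$ therefore consists of one component $E_0$ that is not a point cone, together with point cones each attached to $E_0$ along one plane. If $E_0$ is non-compact, it has only one plane over $o$, so there is only one cone.

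Let $E_0$ be compact. Then $E_0'$ is $(\mathbb P^3,\mathcal O(1))$ or a line cone, and all its planes $D$ are numerically equivalent. Suppose that at least two cones are attached. Computing on their general planes gives $E_k\cdot D\ge0$ for all $k$, and $E_0\cdot D\ge1$. For $\mathbb P^3$ we even have $E_0\cdot D=L\cdot E_0^2\ge2$. So 3.7(ii) applies to $E_0$, and $\tau_0\ge2$. By 3.7(i), the attached cones then lie in the non-klt locus of $(X,\Delta_0)$, contrary to 3.7(ii).

Finally, let $E_0'$ be a line cone over $B$. A punctured neighborhood of its vertex line in $M_1$ consists of a bundle over $B$ with connected fibers, with lines of $Y$ attached along one fiber. By (2.2.3), $B\simeq\mathbb P^1$. ∎

**7.4.** Let $v$ be the vertex of $Y$, and put $Y^\circ=Y\setminus\{v\}$. From now on, planes of $Y$ are those in the family of $D$. A *directrix* is a horizontal curve of degree $b$ in $Y^\circ$. The sheaf $\mathcal O(i,j)$ has degree $i$ on lines in planes and degree $j$ on directrices.

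By 3.3, $Y\to X$ is unramified in codimension one. Its normal sheaf $N$ has $\det N=\mathcal O(-2,-2)$ and $H^0(N)=0$.

**Lemma.** *The map $Y^\circ\to X$ is an immersion, and $N$ restricts to $\mathcal O(-1)^2$ on every directrix. There are an integer $p\ge1$ and an exact sequence of bundles on $Y^\circ$*
$$0\to\mathcal O(p+1,1)\to N^*\to\mathcal O(1-p,1)\to0.\tag{7.4.1}$$
*If $E_0$ is compact, then $p\ge2$, and $E$ has normal crossings at a general point of $D$.*

*Proof.* Directrices form a smooth family $\mathcal V$ of dimension $b+2$, and only finitely many of them lie in $\Sigma'$. By 3.8, $\mathcal V$ maps bijectively onto an open subset of $M_b$. This subset is therefore lci.

Suppose that $N$ splits as $\mathcal O(j)\oplus\mathcal O(-2-j)$ with $j\ge0$ on a general directrix. The relative tangent bundle of the universal curve over $Y^\circ$ restricts to $\mathcal O(-1)^b$. So the Grauert–Mülich argument [OSS, II.2] gives a saturated subsheaf $\mathcal O(i,j)\subset N$. Here $i<0$, because $H^0(N)=0$.

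Let $S\simeq\mathbb P^1\times\mathbb P^1$ be a general hyperplane section of $Y$, ruled by directrices. Put $\mathcal N=(T_X/T_Y)|_S$, a subsheaf of finite colength in $N|_S$. Then
$$H^0(\mathcal N)=0,\qquad\chi(\mathcal N)\le2(i+1)(j+1)\le0.$$
This contradicts 8.2(i).

So the general splitting is $\mathcal O(-1)^2$, and $M_b$ is reduced along $\mathcal V$. It is isomorphic to $\mathcal V$ away from the finitely many directrices contained in the ramification locus. Being lci, it is normal, and hence is isomorphic to $\mathcal V$.

Thus $H^0(C,(T_X/T_Y)|_C)=0$ for every directrix $C$ not contained in the ramification locus. In particular, $T_Y\to T_X$ drops rank nowhere on $C$. Such curves cover $Y^\circ$, and the first assertion follows.

Consequently $N|_S=\mathcal O(p-1,-1)\oplus\mathcal O(-p-1,-1)$ for some $p\ge0$. Put $l=S\cap D$.

If $E_0$ is non-compact, pull back the ideal of $Y$ to $\mathbb P^2\times(\text{disc})$ near $l$. Its leading term along $D$ is a non-zero section of $N|_l$. So $p\ge1$.

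If $E_0$ is compact, it is unramified in codimension one by 3.3. Its normal direction along $D$ gives a non-zero map $\mathcal O(1)\to N_{D/X}|_l$. This map cannot factor through $N_{D/Y}|_l=\mathcal O$. So the two branches are not tangent, and $p\ge2$.

The Grauert–Mülich argument for lines in planes now gives a saturated subsheaf $\mathcal O(p-1,-1)\subset N$. If it vanished at a point, it would vanish on all directrices through that point, hence on a divisor. So it is a subbundle, and we obtain (7.4.1). ∎

**7.5. Lemma.** *We have $p=1$, and $E_0$ is non-compact.*

*Proof.* Let $\Pi\subset Y$ be a general plane, and let $I_\Pi$ be the ideal of its image. We show that $H^3(X,I_\Pi\otimes T_X)=0$. Then (2.1.1) gives $H^2(\Pi,T_X)=0$, that is, $H^0(\Pi,\Omega^1_X(-3))=0$. By (7.4.1), this forces $p\le1$.

Outside a closed subset of dimension at most one, $F$ is lci. Filter $I_\Pi$ by the powers of $I_F$ and apply duality on $F$. It then suffices to show that, for each $k\ge0$, the bundle
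$$S^kN_F\otimes\Omega_X^1\otimes\omega_F(\Pi)$$
has no sections on this open part of $F$.

Suppose first that $E_0$ is compact. Measure slopes on $\mathbb P(1,1,d,d)$ so that a plane has degree $1$. By 3.3, its normal sheaf $N_0$ has degree $-(d+2)$ and no sections, so $\mu_{\max}(N_0)\le-1$. Since $N_F\subset N_0(D)$ and $N_0^*=N_0(d+2)$, on this component we have
$$\mu_{\max}(N_F)\le0,\qquad\mu_{\max}(\Omega^1_X)\le d+1,\qquad\deg\omega_F=-2d-1.$$
Hence every section vanishes on $E_0$, and so along $D$.

In both cases, a section therefore restricts on $Y$ to a section of $S^kN_F\otimes\Omega_X^1\otimes\omega_Y(\Pi)$. On a general directrix the summands of these three factors have degrees at most $0$, $1$ and $-b-1$. So the section is zero. ∎

**7.6. Lemma.** *We have $b=1$, the map $Y\to X$ is an embedding, and (7.4.1) is exact on all of $Y$.*

*Proof.* Suppose that $b=2$. Let $P\to Y$ be the $\mathbb P^2$-bundle, let $\Pi$ be a general plane, and put $\mathcal N=(T_X/T_P)|_\Pi$. Since $\Pi$ is numerically equivalent to a general plane of $E_0$, Riemann–Roch and 3.1(i) give $\chi(\mathcal N)=0$.

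The sheaf $\mathcal N$ is torsion free and restricts to $\mathcal O\oplus\mathcal O(-2)$ on a general line. In particular $H^0(\mathcal N(-1))=0$. By 3.8.1, we may apply 8.2(ii) to a general pencil of lines in $\Pi$. It shows that $\mathcal N$ has a non-zero section, and that $h^0(\mathcal N|_l)=1$ for the line $l$ of the pencil passing through $v$.

But this section is not torsion on $l$, while $\mathcal N|_l$ has torsion at $v$, where $T_P\to T_X$ drops rank. So $h^0(\mathcal N|_l)\ge2$, a contradiction.

Hence $b=1$. The sheaves $\mathcal O(2,1)$ and $\mathcal O(0,1)$ are Cohen–Macaulay on $Y_1$. So the direct image of (7.4.1) is exact on $Y$, and $H^1(N^*)=0$ on a punctured neighborhood of $v$. Since $\Omega_Y^1$ is reflexive, $\nu^*\Omega^1_X\to\Omega^1_Y$ is surjective at $v$. Thus $Y\to X$ is unramified.

By 7.1, any two branches of $E$ at a point are joined by a chain of branches sharing surfaces. There is only one double surface, and it joins $Y$ to $E_0'$. So $Y\to X$ is injective. ∎

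This proves Theorem 2.4. It remains to find the equations in the last case.

**7.7. The equations.** The module $\bigoplus_jH^0(N^*(j))$ is generated by two sections of $N^*(-1)$ coming from $\mathcal O(1,0)$, and two sections of $N^*$ lifting a basis of $H^0(\mathcal O(0,1))$. In particular $N^*$ is spanned. It is also big, since $c_1^3-2c_1c_2=8$. Vanishing on $\mathbb P(N^*)$ gives
$$H^1(F,S^kN^*(j))=0\qquad(k\ge0,\ j\ge-1).\tag{7.7.1}$$

We have $\det N^*=2L$ and $H^2(X,2L)=0$. So Serre's construction gives a rank two bundle $\mathcal W$ on $X$ with
$$0\to2L\to\mathcal W\xrightarrow{\ \sigma\ }I_F\to0,\qquad\mathcal W|_F=N^*.$$
By (7.7.1), the four generators lift to $\tilde u_1,\tilde u_2\in H^0(\mathcal W(-1))$ and $\tilde z_1,\tilde z_2\in H^0(\mathcal W)$. Put
$$u_i=\sigma\tilde u_i,\quad z_j=\sigma\tilde z_j,\quad x_{ij}=\tilde u_i\wedge\tilde z_j,\quad\varphi=\tilde u_1\wedge\tilde u_2,\quad\psi=\tilde z_1\wedge\tilde z_2.$$
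The Plücker identities read
$$x_{11}x_{22}-x_{12}x_{21}=\varphi\psi,\qquad x_{1j}u_2-x_{2j}u_1=\varphi z_j,\qquad x_{i2}z_1-x_{i1}z_2=\psi u_i.$$
On $F$ we have $\varphi=0$, and the $x_{ij}$ are a basis of the linear forms vanishing at $v$. Since the four sections generate $\mathcal W$, it follows that $\psi(v)\ne0$ and $\tilde u_i(v)=0$.

We can arrange that $\varphi=z_1$. As $H^1(2L)=0$, we can write $\varphi=\sigma\tilde\varphi$. Near $v$, let $\tilde\varphi=a_1\tilde z_1+a_2\tilde z_2$. The functions $x_{ij},z_j$ embed $(X,v)$ as a smooth hypersurface in $\mathbb C^6$, whose section $z=0$ is $F$. So this hypersurface has equation $\det x=\psi\,(a_1z_1+a_2z_2)$, and smoothness gives $\tilde\varphi(v)\ne0$. Thus $\tilde\varphi$ has non-zero image in $H^0(\mathcal O(0,1))$, and we may choose $\tilde z_1=\tilde\varphi$.

Lift the fifth linear form on $F$ to $w\in H^0(L)$. Then $(x,w,z,u)$ embeds $X$ in $W=W(1^5,0,0,-1,-1)$.

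The section $\psi$ extends to $W$. Indeed, let $\mathcal K$ be the kernel of $\mathcal O^2\oplus\mathcal O(1)^2\to N^*$. It has trivial determinant, and $H^1(\mathcal K(j))=0$ for all $j$. The Koszul complex then shows that
$$H^0\big(S^k(\mathcal O^2\oplus\mathcal O(1)^2)(2)\big)\to H^0(S^kN^*(2))$$
is onto for all $k$, and the theorem on formal functions applies.

So $X$ lies in the locus (1.1.5). By 7.8, this locus is a smooth fivefold, so it equals $X$.

**7.8. Example.** Let $X$ be defined by (1.1.5), for instance with $\psi=w^2$. Consider a point of $F=\{z=u=\det x=0\}$.

If $x_{ij}\ne0$ there, three of the equations generate the ideal and can be solved for $x_{3-i,3-j}$, $u_{3-i}$ and $z_{3-j}$. At the vertex $\psi\ne0$, and three of the equations generate the ideal and can be solved for $z_1,u_1,u_2$. Hence $X$ is a smooth fivefold.

The weights of the five Pfaffians sum to $4$, so $K_X=(K_W+\mathcal O(2))|_X=\mathcal O(-1)$. The exceptional locus is
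$$\{u=0\}=F\cup\{u=z_1=x_{11}=x_{21}=0\}=F\cup(\mathbb P^2\times\text{disc}).$$
So the contraction is flipping.

On the chart $u_1=1$, the flip is the hypersurface $x_{12}z_1-x_{11}z_2=\psi$ in the coordinates $x_{11},x_{12},w,z_1,z_2,u_2$. It has a curve of ordinary double points. This completes the proof of Theorem 1.1.

## 8. Appendix: non-reduced families of rational curves

**8.1. Assumptions.** Let $P$ be a smooth threefold with a morphism to $X$. Let $\mathcal V$ be an irreducible open set of free smooth rational curves on $P$, none of which is contained in the ramification locus. Assume that $\mathcal V$ is the reduction of an open subset $M\subset M_d$ of dimension $d+2$, and that $M$ is not reduced.

Let $\gamma\simeq\mathbb P^1$ be a curve in $\mathcal V$ through a general point, and let $\pi:S\to\gamma$ be the corresponding family. Let $\mathcal N$ be the pull-back of $T_X/T_P$ to $S$.

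**8.2. Lemma.**

(i) *If $H^0(\mathcal N)=0$, then $\chi(\mathcal N)>0$.*

(ii) *Suppose that $\chi(\mathcal N)=0$ and that $\pi_*\mathcal N$ is a line bundle of degree at most $0$. Suppose also that $\gamma$ is general in a family whose general member avoids any given subset of codimension two. Then $H^0(\mathcal N)\ne0$, and $h^0(\mathcal N|_C)=1$ for all $C\in\gamma$.*

*Proof.* Let $\mathcal I\subset\mathcal O_M$ be the nilradical. The fiber of $\mathcal I/\mathcal I^2$ at $C$ is dual to $H^0(\mathcal N|_C)$, and the dual of $(\mathcal I/\mathcal I^2)|_\gamma$ is $\pi_*\mathcal N$.

Since $M$ is lci, $\operatorname{Ann}\mathcal I=\omega_{\mathcal V}\otimes\omega_M^{-1}$. Comparing the two deformation complexes gives
$$(\operatorname{Ann}\mathcal I)|_\gamma=\det R\pi_*\mathcal N.$$
This line bundle has degree $\chi(\mathcal N)$, because $R\pi_*\mathcal N$ has rank zero.

Let $n\ge1$ be maximal with $\mathcal I^n\ne0$. As $M$ has no embedded points, multiplication $S^n(\mathcal I/\mathcal I^2)\to\operatorname{Ann}\mathcal I$ is generically surjective.

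(i) The bundle $(\pi_*\mathcal N)^*$ is ample, so $\operatorname{Ann}\mathcal I$ has positive degree on $\gamma$.

(ii) The quotients of symbolic powers $\Lambda_j=\mathcal I^{(j)}/\mathcal I^{(j+1)}$, $1\le j\le n$, are torsion free of rank one. So they are invertible near $\gamma$. Multiplication gives non-zero maps
$$\Lambda_1^{n}\to\Lambda_j\otimes\Lambda_1^{n-j}\to\Lambda_n=\operatorname{Ann}\mathcal I.$$
On $\gamma$ we have $\deg\Lambda_1\ge0=\deg\Lambda_n$. Hence $\deg\Lambda_1=0$, and all these maps are isomorphisms along $\gamma$. Thus $\pi_*\mathcal N$ is trivial and $\mathcal I$ is locally principal along $\gamma$. ∎
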